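\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\FF}{\mathbb F}
\newcommand{\CC}{\mathbb C}
\newcommand{\Ad}{\mathbb A}
\newcommand{\one}{\mathbf 1}
\newcommand{\val}{\operatorname{val}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\bs}{\backslash}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}
\newcommand{\sect}[1]{\begin{center}{\bf #1}\end{center}}
\newcommand{\pf}{\smallskip\noindent{\em Proof.} }
\newcommand{\done}{\hspace*{\fill}$\Box$}

\begin{document}

\title{The fundamental lemma for Fourier orbital integrals:\\ reduction to the unit element.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compare the Fourier orbital integrals on a spherical variety of a semisimple group $G$ with the Kloosterman integrals on a split group $G'$, over local fields of odd positive characteristic. Assume only that the unit elements match. We prove that this forces a lifting of unramified representations from $G'$ to $G$, and that all spherical functions which correspond under this lifting match. The groups and the rank are arbitrary, and the character may be degenerate, as it is for non-tempered liftings. This is the Fourier analogue of the theorem of Clozel, Labesse and Hales for standard conjugacy.
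\end{abstract}

{\bf Introduction.}
Let $G$ be a semisimple group over a local field $F$, acting on a variety $X$. Let $P=MU$ be a parabolic subgroup, and $\psi_U$ a character of $U(F)$. Suppose that the $U$-orbits in an open subset of $X$ are represented by points $s(\gamma)$, where $\gamma$ ranges over a torus $A$. The Fourier orbital integral of a function $\Phi$ on $X(F)$ is
$$
\int_{U(F)}\Phi(us(\gamma))\psi_U(u)\,du .
$$
These integrals are the local factors of the regular terms in a Fourier summation formula (a relative trace formula). For the Whittaker space of a split group $G'$ they are the Kloosterman integrals, and the formula is that of Kuznetsov. To compare two such formulae one needs a fundamental lemma for all spherical functions. The main result of this paper says that, in odd positive characteristic, it suffices to prove it for the unit element. Moreover, the homomorphism of Hecke algebras need not be known in advance. Its existence follows from the case of the unit.

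The question comes from Zinoviev [Z]. For $SO(5)/SO(4)$ and $PGL(2)$ the unit element had been treated by Flicker and Mars (see [F]), and [Z] treats all spherical functions by an explicit computation. It is pointed out in [Z] that no general reduction to the unit was available in the Fourier setting, and the problem of finding one is posed. For standard conjugacy this reduction is due to Clozel [C], Labesse [La] and Hales [H]; see [LMW] for the twisted case. Leslie [Le] carried it out for the Jacquet--Rallis comparison.

For Fourier orbital integrals the Hecke algebra has been treated one comparison at a time: by Mao [M] and Jacquet [J] for unitary periods on $GL(3)$ and $GL(n)$, and by Furusawa, Martin and Shalika [FMS] on $GSp(4)$. The most general method we know is that of Mao and Wan [MW], worked out for the Shalika period on $GL(2n)$. It proves the unit case as well. It requires a family of Hankel transforms on each side, which are obtained from the Godement--Jacquet and Langlands--Shahidi theories, and it uses the temperedness of the spectrum. Our argument uses no such transforms. Nor does it use temperedness, multiplicity one, a Plancherel formula or smooth transfer.

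The proof takes place over the rational function field and has three steps. First, functions supported far out in one direction of $A$ match for trivial reasons. They play the role of Labesse's elementary functions. Second, a tame condition at one auxiliary place makes the spectrum of the summation formula finite. The translates of an elementary function then satisfy a linear recurrence, which carries the equality of the two formulae from far out to everywhere. Third, the tame condition leaves several rational orbits which it cannot tell apart. We separate them by giving the orbit many prescribed singularities, at which the unit orbital integral is a cosine. Once the Hecke algebra is seen to act compatibly on these functions, the results of V.~Lafforgue and Genestier--Lafforgue allow us to pass to the unit. The functions $E_\mu$ below are a case of the canonical lifting of Casselman and Bernstein (cf.\ [SV]). Regular tame characters on the projective line are used, for another purpose, in [GHS].

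The result has the following limits. It concerns regular orbits and linear groups, not metaplectic covers. For $p$-adic fields we obtain it only when $p$ is large in terms of the spherical function. We do not treat the other question raised in [Z], on the relation with smooth transfer.

\head{0. Statement of results.}
Let $\FF$ be a finite field with $q$ elements, of odd characteristic $p$. By $F$ we denote any of the fields $\FF_{q^d}((\varpi))$, $d\ge1$, and by $R$ its ring of integers. Unless we say otherwise, $\psi$ is a character of $F$ with conductor $R$. Let $A\neq1$ be a split torus over $\FF$, let $Y$ be its lattice of cocharacters, and $\val:A(F)\to Y$ the valuation.

\head{Definition.} A {\em Fourier datum} $\mathbf D$ over $A$ consists of the following objects, defined over $\FF$.
\begin{itemize}
\item[(a)] A connected semisimple group $G$, a Borel subgroup $B=TN$, a standard parabolic subgroup $P=MU$, and a homomorphism $\ell:U\to\mathbb G_a$.
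\item[(b)] A quasi-affine $G$-variety $X$ and a $G$-equivariant $\mathbb G_a$-torsor $\tilde X\to X$, possibly trivial.
\item[(c)] A surjective homomorphism $\eta:M\to A$ and a morphism $s:A\to\tilde X$ with $ms(\gamma)=s(\eta(m)\gamma)$. The map $(u,\gamma)\mapsto us(\gamma)$ must identify $U\times A$ with an open subset $X^\circ=\{D\ne0\}$ of $X$. Here $D$ is a regular function on $X$ with $D(us(\gamma))=\chi_0(\gamma)$, where $\chi_0$ is a character of $A$ such that $\chi_0\circ\eta$ is orthogonal to no root in $U$.
\item[(d)] A transfer factor $\Delta(\gamma)=\xi(\val\gamma)^d\,\psi(\epsilon(\gamma))$, where $\xi:Y\to\CC^\times$ is a homomorphism and $\epsilon$ is a regular function on $A$.
\end{itemize}
An element $a\in Y$ is {\em contracting} if two conditions hold. First, $a=\eta\circ\lambda$ for an $\FF$-rational cocharacter $\lambda$ of the centre of $M$ with positive weights on ${\rm Lie}\,U$. Second, $\epsilon$ is a linear combination of characters which are positive on $a$. A {\em comparison} is a pair $(\mathbf D,\mathbf D')$ of data over the same torus, with a common contracting element $a$. Objects attached to $\mathbf D'$ carry a prime.

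\medskip
Let $V$ be the space of locally constant functions $\Phi$ on $\tilde X(F)$ which satisfy $\Phi(x+c)=\psi(c)\Phi(x)$ and have compact support in $X(F)$. The group $G(F)$ acts by $(g\Phi)(x)=\Phi(g^{-1}x)$. Put $K=G(R)$. The {\em unit} $\one\in V^K$ is supported over $X(R)$ and equals $1$ on $\tilde X(R)$. Give $U(R)$ volume $1$ and put
$$
\Psi(\gamma,\Phi)=\Delta(\gamma)\int_{U(F)}\Phi(us(\gamma))\psi(\ell(u))\,du,\qquad \gamma\in A(F).
$$
The integral converges and is locally constant in $\gamma$, since the part of the support of $\Phi$ where $|D|\ge c>0$ is compact in $X^\circ(F)$. We say that $\Phi\in V$ and $\Phi'\in V'$ {\em match} if $\Psi(\gamma,\Phi)=\Psi'(\gamma,\Phi')$ for all $\gamma$. We call $\Phi$ {\em null} if $\Psi(\gamma,\Phi)=0$ for all $\gamma$.

\head{Examples.}
(1) Let $G$ be split, $P=B$, $A=T$ and $X=G/N^-$. Let $\ell$ and $\ell^-$ be homomorphisms of $N$ and $N^-$ to $\mathbb G_a$ given by non-zero linear forms on all the simple root groups. Take $\tilde X=G/\ker\ell^-$, $s(\gamma)=\gamma$, and any $\Delta$. We call this a {\em Kloosterman datum}.

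(2) Let $G=SO(n)$ act on the quadric $2x_1x_n+Q(x_2,\dots,x_{n-1})=c$, where $Q$ is non-degenerate and $c\in\FF^\times$. Let $P$ be the stabilizer of the first coordinate line, $A=\mathbb G_m$, $s(\alpha)=(c\alpha/2,0,\dots,0,\alpha^{-1})$ and $D=x_n$. The torsor is trivial. For $n=3$, $Q=x_2^2$ and $c=1$, the variety is the quotient of $PGL(2)$ by its diagonal torus, and
\begin{equation}\label{conic}
u(x)s(\alpha)=\Bigl(\frac{\alpha^2-x^2}{2\alpha},\ \frac x\alpha,\ \frac1\alpha\Bigr).
\end{equation}
With $\ell(u(x))=x$ and any $\Delta$ we call this a {\em conic datum}. Up to a change of coordinates, [Z] compares the case $n=5$ with a conic datum.

(3) The variety of Hermitian matrices of determinant one, and the quotient of $PGL(2n)$ by the Shalika subgroup, give Fourier data. They are compared with Kloosterman data for $SL(n)$ and $SO(2n+1)$; see [N], [J], [MW].

\medskip
Let $\delta_B$ and $\delta_P$ be the modulus characters. For an unramified character $\chi$ of $A(F)$, let $\pi_\chi$ be the representation of $G(F)$ obtained by normalized induction from the character
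\begin{equation}\label{pichi}
\delta_B^{-1/2}\delta_P\cdot\bigl(\chi\cdot\xi^d\circ\val\bigr)\circ\eta
\end{equation}
of $T(F)$. If $P\ne B$, its Satake parameter is never tempered.

\head{Definition.} Spherical functions $f\in C_c(K\bs G(F)/K)$ and $f'\in C_c(K'\bs G'(F)/K')$ are {\em corresponding} if $\tr\pi_\chi(f)=\tr\pi'_\chi(f')$ for all $\chi$. They are {\em matching} if $f\one$ matches $f'\one'$. Here $K$ and $K'$ have volume $1$.

\medskip
Our only hypothesis on a comparison is the fundamental lemma for the unit:
$$
\one\ \mbox{ matches }\ \one',\ \mbox{ for all $d\ge1$ and all $\psi$ with conductor $R$.}\eqno{\rm(U)}
$$

\head{Theorem 1.} {\em Let $(\mathbf D,\mathbf D')$ be a comparison which satisfies {\rm(U)}, where $\mathbf D'$ is a Kloosterman datum. Then, for every $F$ and $\psi$:

{\rm(1)} To each spherical function $f$ on $G(F)$ there corresponds a unique spherical function $f'$ on $G'(F)$. Thus $\pi'_\chi\mapsto\pi_\chi$ defines a lifting of Satake parameters.

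{\rm(2)} If $f$ and $f'$ are corresponding, then they are matching.}

\head{Theorem 2.} {\em Let $(\mathbf D,\mathbf D')$ be a comparison which satisfies {\rm(U)}. There is a constant $q_0$, depending only on the root data and on $\eta$, such that the following holds when $q^d>q_0$.

{\rm(1)} If $\mathbf D'$ is a conic datum, corresponding functions are matching.

{\rm(2)} If $\mathbf D'$ is a Kloosterman datum and $I$, $I'$ are the standard Iwahori subgroups, there is a linear map $V'^{I'}\to V^I$ which takes each function to a matching one. It intertwines the actions of the centres of the Iwahori--Hecke algebras, via $f\mapsto f'$.}

\head{Corollary.} {\em Suppose that a comparison is defined over $\mathbb Z[1/m]$, that $G$ is split and $\mathbf D'$ is a Kloosterman datum, and that $\xi\circ\val$, $\xi'\circ\val$ are absolute values of algebraic characters. Assume that the units match, for all $\psi$ with conductor $R$, over all $p$-adic fields with $p$ large. Then for each cocharacter $\nu$ there is $p(\nu)$ with the following property. Over every $p$-adic field with $p>p(\nu)$, the characteristic function of $K\nu(\varpi)K$ has a corresponding function and matches it.}

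\medskip
Section I is local. It constructs functions $E(\rho)\in V^I$, $\rho\in\CC[Y]$, on which the Hecke algebra acts by multiplication of $\rho$. Section II studies the summation formula. Section III shows that $E(\rho)$ matches $E'(\rho)$ and that the Hecke algebra preserves null functions. The theorems follow from these two facts.

\sect{I. Elementary functions and Kloosterman integrals.}

\noindent{\bf I.1. The Iwahori--Hecke algebra.}
Let $I$ and $I_1$ be the subgroups of $K$ whose reductions modulo $\varpi$ lie in $B$ and in $N$. Let $\Lambda$ be the group of $F$-rational cocharacters of $T$, and $W$ the Weyl group over $F$. Write $\av_J$ for the average over a compact group $J$. Denote by $f^\vee\in\CC[\Lambda]^W$ the Satake transform of $f$. We use the following standard facts about a smooth representation $\mathcal V$ of $G(F)$; see [Bo], [Lu], [V].

(H1) There is a homomorphism $\theta$ from $\CC[\Lambda]$ to the Iwahori--Hecke algebra such that, for dominant $\nu$, the element $\theta(e^\nu)$ acts on $\mathcal V^I$ as $\delta_B(\nu(\varpi))^{-1/2}\av_I\circ\,\nu(\varpi)$. In this formula $\av_I$ can be replaced by $\av_{N(R)}$. The element $\theta(f^\vee)$ is central, and acts on $\mathcal V^K$ as $f$.

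(H2) The projection $\mathcal V^I\to(\mathcal V_N)^{T(R)}$ is bijective, and so is the one for $N^-$. The projection $\mathcal V^{I_1}\to\mathcal V_N$ is injective.

Define a ring homomorphism $b:\CC[\Lambda]\to\CC[Y]$ by
$$
b(e^\nu)=b_\nu e^{\eta\nu},\qquad b_\nu=(\delta_B^{-1/2}\delta_P)(\nu(\varpi))\,\xi(\eta\nu)^d .
$$
By (\ref{pichi}), the functions $f$ and $f'$ correspond if and only if $b(f^\vee)=b'(f'^\vee)$.

\head{I.2. Elementary functions.}
For $\mu\in Y$, let $\Phi_\mu\in V$ be the function which is supported over the points $us(\gamma)$ with $u\in U(R)$ and $\val\gamma=\mu$, and equals $\xi(\mu)^{-d}$ at these points. In the next lemma $\psi$ is any non-trivial character.

\head{Lemma 1.1.} {\em
{\rm(1)} If $\psi$ is trivial on $R$ and $\gamma\in A(R)$, then $\Psi(\gamma,\one)=1$.

{\rm(2)} For every $\mu$, the function $\Phi_{\mu+na}$ is $I$-fixed for all large $n$. If $\Phi_\mu$ is $I$-fixed and $\nu$ is dominant, then $\theta(e^\nu)\Phi_\mu=b_\nu\Phi_{\mu+\eta\nu}$.

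{\rm(3)} For every $\mu$ and all large $n$ there is a function in $V$, fixed by some Iwahori subgroup, whose orbital integral is the characteristic function of $\{\val\gamma=\mu+na\}$. If $\psi$ is trivial on $R$, we can take $\Phi_{\mu+na}$.}

\pf (1) If $us(\gamma)$ lies over $X(R)$, then $D$ is a unit at this point. So it lies over $X^\circ(R)$, that is, $u\in U(R)$. The integrand is $1$ on $U(R)$, and $\Delta(\gamma)=1$.

(2) For dominant $\nu$, the group $\nu(\varpi)U(R)\nu(\varpi)^{-1}$ has index $\delta_P(\nu(\varpi))^{-1}$ in $U(R)$. Hence
\begin{equation}\label{avg}
\av_{U(R)}\,\nu(\varpi)\Phi_\mu=\delta_P(\nu(\varpi))\,\xi(\eta\nu)^d\,\Phi_{\mu+\eta\nu}.
\end{equation}
The right side is $M(R)$-invariant, so it is also the average over $N(R)$. This proves the second claim.

Let $J=U(R)M(R)U^-_1$ be the parahoric subgroup attached to $P$, where $U_1^-$ is the first congruence subgroup of $U^-(R)$. For large $n$ the function $\lambda(\varpi)^n\Phi_\mu$ is fixed by $M(R)U_1^-$. Its average over $U(R)$ is therefore fixed by $J\supset I$. By (\ref{avg}) this average is a non-zero multiple of $\Phi_{\mu+na}$.

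(3) Choose $j\ge0$ such that $\psi\circ\ell$ is trivial on $\lambda(\varpi)^jU(R)\lambda(\varpi)^{-j}$. If $\psi(R)=1$, take $j=0$. For large $n$ we have $\psi(\epsilon(\gamma))=1$ whenever $\val\gamma=\mu+na$. A multiple of $\lambda(\varpi)^j\Phi_{\mu+(n-j)a}$ then has the required properties. \done

\head{Definition.} Put $\tau=b_\lambda^{-1}\theta(e^\lambda)$, an invertible element of the Iwahori--Hecke algebra. Put
$$
E_\mu=\tau^{-n}\Phi_{\mu+na}\qquad(n\mbox{ large}).
$$
By Lemma 1.1(2) this does not depend on $n$. Let $E:\CC[Y]\to V^I$ be the linear map with $E(e^\mu)=E_\mu$. The same lemma gives
\begin{equation}\label{equiv}
\theta(h)E(\rho)=E(b(h)\rho)\qquad(h\in\CC[\Lambda],\ \rho\in\CC[Y]).
\end{equation}
For general $\mu$ the function $E_\mu$ is not supported over $X^\circ$, and its orbital integrals are not elementary.

\head{I.3. The Kloosterman and conic data.}
In this subsection $\mathbf D$ is a Kloosterman datum or a conic datum, and $\psi$ has conductor $R$. So $G$ is split and $U=N$. Each $\Psi(\gamma,\cdot)$ is a Whittaker functional on $V$ for the generic character $\psi\circ\ell$.

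\head{Lemma 1.2.} {\em There is $\rho\in\CC[Y]$ such that $\one-E(\rho)$ is null. For a Kloosterman datum the map $E:\CC[Y]\to V^I$ is bijective.}

\pf We use the known structure of the Gelfand--Graev representation (cf.\ [BH], [ChS]). Let $\mathcal M$ be compactly induced from the character $\overline\psi\circ\ell$ of $N(F)$. Let $m_I,m_K\in\mathcal M^I$ be supported on $N(F)I$ and $N(F)K$, and equal to $1$ on $I$ and on $K$.

For $\sigma\ne1$ in $W$, the group $N\cap\sigma N^-\sigma^{-1}$ contains a simple root group. Hence only the open Bruhat cell contributes to $\mathcal M_{N^-}$, and $\mathcal M_{N^-}=C_c^\infty(T(F))$. The image of $m_I$ is a non-zero multiple of the characteristic function of $T(R)$. For dominant $\nu$ the transpose of $\theta(e^\nu)$ is a multiple of $\av_I\circ\,\nu(\varpi)^{-1}$, which induces a multiple of a translation on $\mathcal M_{N^-}$. By (H2), $m_K={}^t\theta(h)m_I$ for some $h\in\CC[\Lambda]$. Pair this identity with the function $g\mapsto\Psi(\gamma,g\Phi)$. After rescaling $h$ we obtain
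$$
\Psi(\gamma,\av_K\Phi)=\Psi(\gamma,\theta(h)\Phi)\qquad(\Phi\in V^I).
$$

The function $\Phi_0$ is the restriction of $\one$ to the points whose reduction lies in $X^\circ$. It is $I$-fixed, so $E_0=\Phi_0$. The variety $X$ is homogeneous with connected stabilizers. By Lang's theorem $K$ is transitive on $X(\FF_{q^d})$, so $\av_K\Phi_0=c\one$ with $c>0$. By (\ref{equiv}) we can take $\rho=c^{-1}b(h)$.

For a Kloosterman datum the same argument with Bruhat cells gives $V_N=C_c^\infty(T(F))$. The image of $E_\mu$ is a non-zero multiple of the characteristic function of $\mu(\varpi)T(R)$. The last claim follows from (H2). \done

\medskip
Let $\beta_1,\dots,\beta_m\in Y$ be the simple coroots in the Kloosterman case. In the conic case let $m=1$, and let $\beta_1$ be the identity of $\mathbb G_m$. In both cases $a$ is a linear combination of the $\beta_i$ with positive rational coefficients.

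\head{Lemma 1.3.} {\em There are functions $c_1,\dots,c_m$ on $A$, each the product of a constant in $\FF^\times$ and a character, with the following properties. The characters are linearly independent and not divisible by $p$, and $\langle c_i,\beta_i\rangle=2$. If $n\ge2$ is even, $\val\gamma=-n\beta_i$ and $c_i(\gamma)=y^2$ with $y\in F$, then
$$
|\Psi(\gamma,\one)|=C\,|\psi(y)+\psi(-y)|,
$$
where $C>0$ depends only on $F$, $i$ and $n$.}

\pf Note that $|\Delta(\gamma)|$ depends only on $\val\gamma$. In the conic case, for $|\alpha|>1$, the point (\ref{conic}) is integral exactly when $x\in\pm\alpha+R$. So we take $c_1(\alpha)=\alpha^2$.

In the Kloosterman case let $\alpha$ be the simple root with coroot $\beta_i$, and $P_\alpha=M_\alpha U_\alpha$ the parabolic subgroup of semisimple rank one attached to it. Write $u=u_1x_\alpha(x)$ with $u_1\in U_\alpha(F)$, and suppose that $u\gamma\in KN^-(F)$. Embed $G/P_\alpha^-$ in a projective space by means of a lowest weight vector $v_0$. The vector $u\gamma v_0$ is integral, and it is a unit multiple of $u_1v_0$, whose $v_0$-coordinate is $1$. Hence $u_1P^-_\alpha$ is an $R$-point of the open cell, that is, $u_1\in U_\alpha(R)$.

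We are reduced to $M_\alpha$. For $|z|>1$ the identity
$$
\begin{pmatrix}1&x\\0&1\end{pmatrix}\begin{pmatrix}z&0\\0&z^{-1}\end{pmatrix}
=\begin{pmatrix}0&x/z\\-z/x&1/z\end{pmatrix}\begin{pmatrix}1&0\\z^2/x&1\end{pmatrix}
$$
shows that our integral is that of $\psi(c'x+c''\alpha(\gamma)/x)$ over $|x|=|\varpi|^{-n}$, where $c',c''\in\FF^\times$. Put $c_i=4c'c''\alpha$. The integral becomes a positive multiple of
$$
\int_{R^\times}\psi\bigl(y(x+x^{-1})/2\bigr)\,dx,\qquad |y|=|\varpi|^{-n}.
$$
The integral over a coset of $1+\varpi^{n/2}R$ vanishes unless $x\equiv\pm1\bmod\varpi^{n/2}$. On these two cosets the integrand is $\psi(\pm y)$. \done

\medskip
Let now $\mathbf D$ be a Kloosterman datum, so that $\Lambda=Y$. Define the Weyl operator
$$
\mathcal W(h)=\sum_{\sigma\in W}\sigma\Bigl(h\prod_{\alpha>0}(1-e^{-\alpha^\vee})^{-1}\Bigr).
$$
It is a $\CC[\Lambda]^W$-linear projection of $\CC[\Lambda]$ onto $\CC[\Lambda]^W$.

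\head{Lemma 1.4.} {\em The function $\theta(h)\one$ is null if and only if $\mathcal W(h)=0$.}

\pf The Casselman--Shalika formula ([CS], in the form given in [FGKV]) says that, for $\Phi\in V^K$ and dominant $\nu$,
$$
\Psi(\gamma,\theta(\mathcal We^\nu)\Phi)=\delta_B(\nu(\varpi))^{-1/2}\,\Psi(\gamma,\nu(\varpi)\Phi).
$$
By (H1) the right side is $\Psi(\gamma,\theta(e^\nu)\Phi)$. The dominant monomials generate $\CC[\Lambda]$ as a $\CC[\Lambda]^W$-module, since each $e^\nu$ is a root of a monic polynomial over $\CC[\Lambda]^W$ with invertible constant term. Hence $\theta(h)\one$ and $\theta(\mathcal Wh)\one$ have the same orbital integrals, for every $h$.

Suppose that $\mathcal Wh=\sum c_\nu\mathcal We^\nu\ne0$, where the sum is over dominant $\nu$. If $u\gamma\in KN^-(F)$, then $-\val\gamma$ is a non-negative combination of positive coroots. So $\Psi(\mu(\varpi),\nu(\varpi)\one)$ vanishes unless $\nu-\mu$ is such a combination. It is non-zero for $\mu=\nu$, by the proof of Lemma 1.1(1). Take $\mu$ maximal with $c_\mu\ne0$. Then $\Psi(\mu(\varpi),\theta(h)\one)\ne0$. \done

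\sect{II. The Fourier summation formula.}

\noindent{\bf II.1. Admissible functions.}
Let $k=\FF(t)$, and let $\Ad$ be its ring of ad\`eles. Let $v$ be the place $t=0$. Put $\psi_0(x)=\exp(2\pi i\Tr_{\FF/\FF_p}(x)/p)$. Fix a polynomial $\wp\in\FF[t]$ with $\wp(0)\ne0$, and define a character of $\Ad/k$ by
$$
\psi_w(x)=\psi_0\bigl(\Tr_{\FF_w/\FF}{\rm Res}_w(x\wp\,dt)\bigr).
$$
Here $\FF_w$ is the residue field at $w$. We call $w$ {\em good} if it is finite and $\wp$ is a unit at $w$. Then $\psi_w$ has conductor $R_w$. Each completion $k_w$ is a field $F$ as in Section 0, with $d=\deg w$. We add a subscript $w$ to the local objects.

Fix a comparison $(\mathbf D,\mathbf D')$. For a standard Levi subgroup $L$ of $G$ over $\FF$, let $A_L$ be the maximal split torus in its centre. Choose a finite set of cocharacters $\omega$ of $T$ over $\overline\FF$ which contains a basis of $X_*(T)$ and a basis of each $X_*(A_L)$. Consider the elements
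$$
\eta(\sigma\omega)\quad\mbox{and}\quad\eta(\sigma\omega-\omega),
$$
where $\sigma$ ranges over the absolute Weyl group, and the analogous elements for $\mathbf D'$. Let $\Omega\subset Y$ be the finite set of those which are not zero. A character $\kappa$ of $A(\FF_w)$ is called {\em generic} if $\kappa\circ\nu$ is non-trivial on $\FF^\times$ for every $\nu\in\Omega$.

For a good place $w$ and a function $\phi$ on $A(\FF_w)$, let $\Phi[\phi]\in V_w$ be supported over $X^\circ(R_w)$, with value $\phi(\gamma\bmod\varpi)$ at $us(\gamma)$. It is fixed by $I_1$. Its orbital integral is $\phi(\gamma\bmod\varpi)$ on $A(R_w)$ and $0$ elsewhere. So $\Phi[\phi]$ matches $\Phi'[\phi]$.

\head{Definition.} A product $\Upsilon=\otimes_{w\ne v}\Upsilon_w$, with $\Upsilon_w=\one$ for almost all $w$, is {\em admissible} if there is a good place $o\ne v$, over which $G$ splits, such that:
\begin{itemize}
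\item[(i)] $\Upsilon_o=\Phi[\phi]$, where $\phi$ is a linear combination of generic characters;
\item[(ii)] every other $\Upsilon_w$ is fixed by an Iwahori subgroup.
\end{itemize}
A pair $(\Upsilon,\Upsilon')$ is {\em admissible} if both members are admissible and $\Upsilon_w$ matches $\Upsilon'_w$ for all $w\ne v$.

\medskip
For $\Phi$ in the restricted tensor product of the $V_w$ put
$$
\Theta_\Phi(g)=\sum_{x\in X(k)}\Phi(g^{-1}\tilde x),\qquad
\mathcal J(\Phi)=\int_{U(k)\bs U(\Ad)}\Theta_\Phi(u)\,\overline\psi(\ell(u))\,du,
$$
where $\tilde x\in\tilde X(k)$ is any lift of $x$. Since $X$ is quasi-affine, a compact subset of $X(\Ad)$ contains finitely many rational points. So $\Theta_\Phi$ is a smooth function on $G(k)\bs G(\Ad)$, and $\Phi\mapsto\Theta_\Phi$ is $G(\Ad)$-equivariant.

If $\Upsilon$ is admissible, only points of $X^\circ(k)$ contribute to $\mathcal J(\Phi_v\otimes\Upsilon)$, by (i). We have $\prod_w\Delta_w(\gamma)=1$ for $\gamma\in A(k)$. Unfolding gives the summation formula
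\begin{equation}\label{sum}
\mathcal J(\Phi_v\otimes\Upsilon)=\sum_{\gamma\in A(k)}\Psi_v(\gamma,\Phi_v)\prod_{w\ne v}\Psi_w(\gamma,\Upsilon_w).
\end{equation}
As $U(k)\bs U(\Ad)$ is compact, the right side has finitely many non-zero terms. This is so whether or not $\Upsilon$ is admissible.

\head{II.2. The spectrum.}
Fix an admissible $\Upsilon$. Let $\Pi=\otimes\Pi_w$ be the $G(\Ad)$-module generated by $V_v^I\otimes\Upsilon$. The functions in $\Theta(\Pi)$ need not be cuspidal. The next proposition shows that nevertheless they involve no continuous family.

\head{Proposition 2.1.} {\em The module $\Theta(\Pi)$ embeds in a direct sum of representations induced from irreducible cuspidal automorphic representations $\pi$ of standard Levi subgroups $L$, where $L=G$ is allowed. Each $\pi$ has central character of finite order after a twist by a character with values in $q^{\mathbb Q}$. The vectors in this sum which are fixed by a given compact open subgroup form a finite dimensional space.}

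\pf {\em Step 1.} We work at the place $o$, where $G$ is split. Let $\mathfrak X$ be the variety of smooth characters of $T(k_o)$. Let $\mathfrak Y\subset\mathfrak X$ consist of the characters $\delta_B^{-1/2}\delta_P\cdot(\chi\circ\eta)$, where $\chi$ is a character of $A(k_o)$ whose restriction to $A(R_o)$ comes from a generic character $\kappa$ of $A(\FF_o)$. The set $\mathfrak Y$ is a finite union of cosets of a subtorus, so it is closed.

An element $z$ of the Bernstein centre of $G(k_o)$ defines a $W$-invariant regular function $\hat z$ on $\mathfrak X$. It acts on the normalized Jacquet module for a Levi subgroup $L$ through its image in the Bernstein centre of $L$; see [BD]. We claim that $z\Pi_o=0$ if $\hat z$ vanishes on $\mathfrak Y$.

Indeed, the $N$-coinvariants of the functions supported over $X^\circ$ form the space $C_c^\infty(A(k_o))$. The normalized action of $T(k_o)$ on it is translation through $\eta$, multiplied by $\delta_B^{-1/2}\delta_P$. The Mellin transform of the image of $\Upsilon_o$ is supported on the characters $\chi$ above. So $z\Upsilon_o$ has image $0$ in the Jacquet module. As $z\Upsilon_o$ is $I_1$-fixed, it is $0$ by (H2). This proves the claim.

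{\em Step 2.} The points of $\mathfrak Y$ have trivial stabilizers in $W$. For suppose that $\sigma^{-1}$ fixes such a point. Then $\kappa\circ\eta(\sigma\omega-\omega)$ is trivial for all $\omega$ in our basis of $X_*(T)$. Since $\kappa$ is generic, $\eta\circ\sigma=\eta$. So $\sigma$ fixes $\chi_0\circ\eta$, whose stabilizer is $W_M$ by condition (c). Then $\sigma$ fixes $\delta_P$ and $\chi\circ\eta$, hence also $\delta_B$. Thus $\sigma=1$.

Let $Q=LU_Q$ be a standard parabolic subgroup over $\FF$. By what we have just shown, $\mathfrak X/W_L\to\mathfrak X/W$ is \'etale over the image of $\mathfrak Y$. The elements $z$ of Step 1 therefore generate the full ideal of the reduced subvariety $W\mathfrak Y/W_L$. Hence the Bernstein centre of $L(k_o)$ acts on the normalized Jacquet module $(\Pi_o)_{U_Q}$ through the ring of regular functions on this subvariety.

{\em Step 3.} An element $x\in A_L(k_o)$ belongs to the Bernstein centre of $L(k_o)$, as the function ``evaluate at $x$''. Consider the part of $\sigma^{-1}\mathfrak Y$ which belongs to a fixed $\kappa$, and suppose that its characters are trivial on $A_L(\FF)$. Then $\kappa\circ\eta(\sigma\omega)$ is trivial on $\FF^\times$ for all $\omega$ in our basis of $X_*(A_L)$. Since $\kappa$ is generic, all these $\eta(\sigma\omega)$ are zero. So the characters in this part have one and the same restriction to $A_L(k_o)$, with values in $q^{\mathbb Z/2}$. It follows that on the $A_L(\FF)$-coinvariants of $(\Pi_o)_{U_Q}$ the group $A_L(k_o)$ acts semisimply, by finitely many such characters.

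{\em Step 4.} The constant term of $\Theta_\Phi$ along $Q$ defines an $L(\Ad)$-equivariant map from $\Pi_{U_Q}$ to the functions on $L(k)\bs L(\Ad)$. The central subgroup $A_L(\FF)$ of $L(k)$ acts trivially on these functions. For $w\ne o$ the module $\Pi_w$ is generated by its Iwahori-fixed vectors. So the same holds for $(\Pi_w)_{U_Q}$, and $A_L(R_w)$ acts trivially on it. Hence our map factors through the coinvariants of $A_L(\FF)$ acting at the place $o$ alone.

Now $A_L(k)A_L(k_o)$ is cocompact in $A_L(\Ad)$. By Step 3, the constant term $\varphi_Q$ of any $\varphi\in\Theta(\Pi)$ is a finite sum of eigenfunctions of $A_L(\Ad)$. Their characters are products of characters of finite order and characters with values in $q^{\mathbb Q}$. At a given level only finitely many characters can occur.

By Harder's theorem ([Ha]; see also [MWa, I.2 and I.3]), the cusp forms on $U_Q(\Ad)L(k)\bs G(\Ad)$ with a given level and a given character of $A_L(\Ad)$ form a finite dimensional space. They are compactly supported modulo $A_L(\Ad)$. So the cuspidal projection $\varphi_Q^{\rm cusp}$ is defined, and it depends equivariantly on $\varphi$. The map $\varphi\mapsto(\varphi_Q^{\rm cusp})_Q$ is injective, because $\varphi_Q$ is cuspidal when $Q$ is minimal with $\varphi_Q\ne0$. This is the required embedding. \done

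\medskip
Choose a compact open subgroup $K^v=\prod_{w\ne v}K_w$ which fixes $\Upsilon$. Choose a finite set $\Sigma$ of places, containing $v$ and $o$, outside of which $K_w=G(R_w)$ and $\Upsilon_w=\one$. Let $\mathcal A$ be the space of $IK^v$-fixed vectors in $\Theta(\Pi)$. By Proposition 2.1 it is finite dimensional.

\head{Proposition 2.2.} {\em For every $h\in\CC[\Lambda_v]^W$ there is an element $H$ of the spherical Hecke algebra outside $\Sigma$ which acts on $\mathcal A$ as $\theta(h)$.}

\pf Consider the finitely many summands in Proposition 2.1 which have non-zero $IK^v$-fixed vectors. On the fixed vectors of each, both $\theta(h)$ and the Hecke algebra outside $\Sigma$ act by scalars. Distinct characters of an algebra are linearly independent. So it suffices to show that two summands with the same Hecke eigenvalues outside $\Sigma$ have the same eigenvalue of $\theta(h)$.

Identify $\CC$ with $\overline{\mathbb Q}_l$, $l\ne p$. We use the following theorem ([L, Th\'eor\`eme 0.1 and Section 12], [GL, Th\'eor\`eme 0.1 and the last section]; see also [GHS, Section 2]). To a cuspidal representation $\pi$ of $L(\Ad)$ with central character of finite order one can attach a continuous parameter ${\rm Gal}(\overline k/k)\to{}^LL$. At every place $w$ the semisimplification of its restriction is the local parameter of $\pi_w$. Local parameters are compatible with normalized induction, and for an unramified representation they give the Satake parameter.

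The twists in Proposition 2.1 take values in the $l$-adic units. So each summand has a continuous parameter $\varrho$ with values in ${}^LG$. Let $w=v$ or $w\notin\Sigma$. Then $\pi_w$ is a subquotient of an unramified principal series. If $r$ is a finite dimensional representation of ${}^LG$ and ${\rm Fr}_w$ is any Frobenius element at $w$, it follows that $\tr r(\varrho({\rm Fr}_w))$ is the scalar by which $\theta(\tr r)$ acts on the Iwahori-fixed vectors at $w$. Here $\tr r$ is viewed as an element of $\CC[\Lambda_w]^W$, and these elements span $\CC[\Lambda_w]^W$.

If two summands agree outside $\Sigma$, their functions $\tr r\circ\varrho$ are equal by Chebotarev's theorem. Evaluating at ${\rm Fr}_v$ completes the proof. \done

\sect{III. Matching of orbital integrals.}

In this section $(\mathbf D,\mathbf D')$ is a comparison which satisfies (U), and $\mathbf D'$ is a Kloosterman or a conic datum. The symbols $\beta_i$ and $c_i$ refer to Lemma 1.3 for $\mathbf D'$.

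\head{III.1. Separation of the orbits.}
Choose positive integers $e_\nu$, $\nu\in\Omega$, such that
$$
\nu_S=\sum_{\nu\in S}e_\nu\nu\ne0\qquad\mbox{for every non-empty }S\subset\Omega .
$$
This only requires avoiding finitely many proper subspaces. Let $q_0$ be any number with $q_0\ge1+2\max_{i,S}|\langle c_i,\nu_S\rangle|$. Since Frobenius can act on the root data in only finitely many ways, we can take $q_0$ to depend only on the root data and on $\eta$.

\head{Proposition 3.1.} {\em Let $q>q_0$, $\Phi\in V_v$ and $\Phi'\in V'_v$. Suppose that $\mathcal J(\Phi\otimes\Upsilon)=\mathcal J'(\Phi'\otimes\Upsilon')$ for all admissible pairs $(\Upsilon,\Upsilon')$. Then $\Phi$ matches $\Phi'$.}

\pf Put $\Xi(\gamma)=\Psi_v(\gamma,\Phi)-\Psi'_v(\gamma,\Phi')$ and fix $\gamma_v\in A(k_v)$. We shall show that $\Xi(\gamma_v)=0$.

Let $x$ generate $\FF^\times$, and put $t_S=\nu_S(x)^2\in A(\FF)$, with $t_\emptyset=1$. Then
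$$
c_i(t_S\gamma)=x_{i,S}^2\,c_i(\gamma),\qquad x_{i,S}=x^{\langle c_i,\nu_S\rangle}.
$$
If $S\ne\emptyset$, then $x_{i,S}\ne\pm1$ for some $i$. Indeed the characters $c_i$ are independent and $q>q_0$.

{\em Step 1: a product of cosines.} For $r,z\in\FF$ put $C_r(z)=\frac12|\psi_0(rz)+\psi_0(-rz)|$. As $p$ is odd, $c\le C_r(z)\le1$ with a constant $c>0$. We claim that there is a finite family $\mathcal R$ of elements of $\FF$, with repetitions, such that $C=\prod_{r\in\mathcal R}C_r$ satisfies
\begin{equation}\label{damp}
C(z)\le\vartheta\,C(1)\quad\mbox{for all }z\in\FF^\times,\ z\ne\pm1,\quad\mbox{where }\vartheta<1 .
\end{equation}
Take first one element $r$ whose trace to $\FF_p$ is $(p+1)/2$. For $z\in\FF_p^\times$ we have $C_r(z)=|\cos(\pi z/p)|$, which is largest exactly at $z=\pm1$. Next, the product of $C_r(z)$ over all $r$ of trace $0$ equals $1$ on $\FF_p$ and is less than $1$ outside $\FF_p$. Including these elements sufficiently many times gives (\ref{damp}).

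{\em Step 2: local conditions.} Fix an integer $j\ge1$. Choose distinct good places of even degree as follows: places $w_1,\dots,w_m$, and a set $Z$ which contains $j$ places ``of type $(i,r)$'' for each $i$ and each member $r$ of $\mathcal R$. Impose the following conditions on $\gamma$.
\begin{itemize}
\item[(i)] At $v$: $\Xi(t_S\gamma)=\Xi(t_S\gamma_v)$ for all $S$.
\item[(ii)] At $w\in Z$ of type $(i,r)$: $\val_w\gamma=-2\beta_i$, and $c_i(\gamma)=y^2$, where $\psi_w(zy)=\psi_0(rz)$ for all $z\in\FF$.
\item[(iii)] At $w_i$: $c_i(\gamma)$ is a square.
\end{itemize}
These conditions are open, and each can be met. Indeed, constants are squares at places of even degree, so $\gamma=1$ satisfies (iii). For (ii), let $\gamma$ range over the elements $\beta_i(\varpi)^{-2}\gamma_0$ with $\gamma_0\equiv1\bmod\varpi$. As $c_i$ is not divisible by $p$, a square root $y$ of $c_i(\gamma)$ ranges over a full coset of $\varpi^{-1}R_w$. So $z\mapsto\psi_w(zy)$ ranges over all characters of $\FF$.

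{\em Step 3: a rational orbit.} By weak approximation there is $\gamma_1\in A(k)$ which satisfies (i)--(iii) and lies in $A(R_{w_i})$ for all $i$. Let $Z_1$ be the finite set of the remaining finite places $w$ which are not good or have $\gamma_1\notin A(R_w)$. Denote by $\varpi_w$ the monic irreducible polynomial of $w$, and put
$$
\gamma=\gamma_1\prod_{w\in Z_1}a(\varpi_w)^{n}\prod_{i=1}^m\beta_i(\varpi_{w_i})^{-n_i}.
$$
If the positive integers $n$ and $n_i$ are divisible by a suitable even integer, then $\gamma$ still satisfies (i)--(iii).

Choose first $n$ so large that Lemma 1.1(3) applies, for both data, to $\val_w\gamma=\val_w\gamma_1+na$ at each $w\in Z_1$. Then choose the $n_i$ so that $\sum n_i\deg(w_i)\beta_i=n'a$ for an integer $n'$. This is possible with $n'$ arbitrarily large, since $a$ is a positive combination of the $\beta_i$. The last product in the definition of $\gamma$ adds $n'a$ to $\val_\infty\gamma$. We take $n'$ so large that Lemma 1.1(3) also applies to $\val_\infty\gamma$.

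{\em Step 4: the test functions.} For $w\in Z_1\cup\{\infty\}$ let $\Upsilon_w$ and $\Upsilon'_w$ be given by Lemma 1.1(3). Their orbital integrals are the characteristic function of $\gamma A(R_w)$. For the moment put the units at all other places $w\ne v$. Let $\mathcal S\subset A(k)$ be the finite set which consists of the $t_S\gamma$ and of the indices of the non-zero terms on the right of (\ref{sum}), for either datum.

Choose a new good place $o$, over which $G$ splits, such that $\mathcal S\subset A(R_o)$ and $\mathcal S$ injects into $A(\FF_o)$. Let $\phi$ be the sum over all $S\subset\Omega$ of $(-1)^{|S|}$ times the characteristic function of the reduction of $t_S\gamma$. The Fourier coefficient of $\phi$ at a character $\kappa$ is a multiple of
$$
\prod_{\nu\in\Omega}\bigl(1-\overline\kappa(\nu(x))^{2e_\nu}\bigr),
$$
which vanishes unless $\kappa$ is generic. Replace the units at $o$ by $\Phi[\phi]$ and $\Phi'[\phi]$. By (U) the pair $(\Upsilon,\Upsilon')$ is now admissible.

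By Lemma 1.1(1), this replacement multiplies each term of (\ref{sum}) by a value of $\phi$ or by $0$. So only the $t_S\gamma$ contribute. Write $\Psi_w(\gamma)$ for the common orbital integral of the two units. The hypothesis of the proposition becomes
\begin{equation}\label{rel}
\sum_{S\subset\Omega}(-1)^{|S|}\,\Xi(t_S\gamma_v)\prod_{w\in Z\cup\{w_1,\dots,w_m\}}\Psi_w(t_S\gamma)=0 .
\end{equation}

{\em Step 5.} By Lemma 1.3, the product in (\ref{rel}) is non-zero for $S=\emptyset$. The same lemma shows that $|\Psi_w(t_S\gamma)/\Psi_w(\gamma)|$ is at most $c^{-1}$ at $w=w_i$, and is equal to $C_r(x_{i,S})/C_r(1)$ at a place of type $(i,r)$. By (\ref{damp}), for $S\ne\emptyset$ the product of these ratios is at most $c^{-m}\vartheta^j$. Hence
$$
|\Xi(\gamma_v)|\le c^{-m}\vartheta^{\,j}\sum_{S\ne\emptyset}|\Xi(t_S\gamma_v)| .
$$
The only dependence on $j$ is through $\vartheta^j$. Letting $j\to\infty$ gives $\Xi(\gamma_v)=0$. \done

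\head{Proposition 3.2.} {\em Let $q>q_0$. The following holds at the place $v$.

{\rm(1)} For every $\rho\in\CC[Y]$, the function $E(\rho)$ matches $E'(\rho)$.

{\rm(2)} If $\Phi\in V^I$ is null and $h\in\CC[\Lambda]^W$, then $\theta(h)\Phi$ is null. The same holds for $\mathbf D'$.}

\pf (1) Fix $\mu\in Y$ and an admissible pair. For $n\in\mathbb Z$ put
$$
u_n=\mathcal J(E_{\mu+na}\otimes\Upsilon)-\mathcal J'(E'_{\mu+na}\otimes\Upsilon').
$$
We have $E_{\mu+na}=\tau^nE_\mu$, and $\tau$ acts invertibly on the finite dimensional space $\mathcal A$. The same is true for $\mathbf D'$. So the sequence $(u_n)$ satisfies a linear recurrence with constant coefficients, whose first and last coefficients are not zero.

For large $n$ we have $E_{\mu+na}=\Phi_{\mu+na}$ and $E'_{\mu+na}=\Phi'_{\mu+na}$. These functions match by Lemma 1.1(3), so $u_n=0$ by (\ref{sum}). Running the recurrence backwards gives $u_0=0$. Now apply Proposition 3.1.

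(2) Fix an admissible $\Upsilon$, and take $H$ as in Proposition 2.2. Then
$$
\mathcal J(\theta(h)\Phi\otimes\Upsilon)=\mathcal J(\Phi\otimes H\Upsilon).
$$
The function $H\Upsilon$ is a sum of admissible functions. Since $\Phi$ is null, the right side vanishes by (\ref{sum}). By Proposition 3.1, $\theta(h)\Phi$ matches $0$. The argument for $\mathbf D'$ is identical. \done

\head{III.2. Proofs of the theorems.}

\smallskip\noindent
{\em The case $q>q_0$, $F=k_v$ and $\psi=\psi_v$.} Write $\sim$ for equality of orbital integrals. By Lemma 1.2 there is $\rho$ with $\one'\sim E'(\rho)$. By (U) and Proposition 3.2(1),
$$
\one\sim\one'\sim E'(\rho)\sim E(\rho).
$$
So both $\one-E(\rho)$ and $\one'-E'(\rho)$ are null. Let $f$ and $f'$ correspond. By Proposition 3.2, (H1) and (\ref{equiv}),
$$
f\one\ \sim\ \theta(f^\vee)E(\rho)=E(b(f^\vee)\rho)\ \sim\ E'(b'(f'^\vee)\rho)=\theta'(f'^\vee)E'(\rho)\ \sim\ f'\one'.
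$$
Thus $f$ and $f'$ are matching.

Let now $\mathbf D'$ be a Kloosterman datum, and $f$ any spherical function. The map $b'$ is an automorphism of $\CC[Y]$, so $b(f^\vee)=b'(\zeta)$ for a unique $\zeta$. To prove Theorem 1(1) we must show that $\zeta$ is $W'$-invariant.

By Lemma 1.2 we can choose $\rho$ with $\one'=E'(\rho)$ exactly. Then $\theta'(h)\one'\sim E(b'(h)\rho)$ for all $h\in\CC[Y]$. If this function is null, so is $E(b(f^\vee)b'(h)\rho)\sim\theta'(\zeta h)\one'$, by Proposition 3.2(2). By Lemma 1.4 this means that
$$
\mathcal W(h)=0\quad\mbox{implies}\quad\mathcal W(\zeta h)=0 .
$$
Apply this to $h-\mathcal W(h)$. With $\zeta_0=\zeta-\mathcal W(\zeta)$ we get $\mathcal W(\zeta_0h)=0$ for all $h$. Take for $h$ the product of the $\sigma\zeta_0$ over all $\sigma\ne1$ in $W'$. Then $\zeta_0h$ is invariant, so $\zeta_0h=\mathcal W(\zeta_0h)=0$. Hence $\zeta_0=0$, as required.

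The map of Theorem 2(2) is $E\circ E'^{-1}$. It has the stated properties by Lemma 1.2, Proposition 3.2(1) and (\ref{equiv}).

\smallskip\noindent
{\em The case $q^d>q_0$.} Replace $\FF$ by $\FF_{q^d}$, and $\xi,\xi'$ by their $d$th powers. This preserves (U), so we may assume that $d=1$. A character with conductor $R$ has the form $x\mapsto\psi_0({\rm Res}(x\wp\,dt))$ with $\wp\in R^\times$. We have treated the case where $\wp$ is a polynomial.

The functions $f\one$ and $E_\mu$ are finite linear combinations of translates of $\one$ and of $\Phi_{\mu+na}$, and these combinations can be chosen independently of $\psi$. So for fixed $\gamma$ their orbital integrals depend only on the restriction of $\psi$ to a bounded set, that is, on $\wp$ modulo a power of $t$. The general case follows. This proves Theorem 2, and Theorem 1 for $q^d>q_0$.

\smallskip\noindent
{\em Theorem 1 for all $q$.} Again we may assume that $F=\FF((t))$. Let $G$ split over $\FF_{q^e}$. For $d\equiv1\bmod e$ put $F_d=\FF_{q^d}((t))$, with the character $\psi\circ\Tr$. The lattice $\Lambda$ and the group $W$ do not depend on such $d$. Call a function of $d$ {\em exponential} if it is a finite sum $\sum c_iz_i^d$ with $z_i\in\CC^\times$. An exponential function which vanishes for all large $d\equiv1\bmod e$ vanishes at $d=1$.

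Fix $h\in\CC[\Lambda]^W$. Let $f_d$ be the spherical function over $F_d$ with Satake transform $h$, and let $\zeta_d=b'^{-1}b(h)$, computed over $F_d$. The coefficients of $\zeta_d$ are exponential. Since $\zeta_d$ is $W'$-invariant for large $d$, it is so for all $d\equiv1\bmod e$. This proves part (1). Let $f'_d$ have Satake transform $\zeta_d$. By Macdonald's formula, $f_d$ and $f'_d$ are combinations of the characteristic functions of a fixed finite set of double cosets, with exponential coefficients.

Fix $\gamma\in A(F)$, and consider the orbital integral attached to one double coset $K\nu(\varpi)K$. It is an integral over the pairs $(u,gK)$ with $g\in K\nu(\varpi)K$ and $g^{-1}us(\gamma)$ integral in $X$. The coordinates of $u$ are regular functions on $X$ divided by powers of $D$. So $u$ is bounded, uniformly in $d$. The integrand depends only on a finite jet of $u$, of order independent of $d$. Up to $\Delta(\gamma)^d$ and a power of $q^d$, the integral is therefore a sum of values of $\psi_0\circ\Tr$ at a regular function, taken over the $\FF_{q^d}$-points of a scheme of finite type over $\FF$. By Grothendieck's trace formula it is exponential.

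Thus $\Psi(\gamma,f_d\one)-\Psi'(\gamma,f'_d\one')$ is exponential. It vanishes for large $d$, hence for $d=1$. \done

\smallskip\noindent
{\em Proof of the Corollary.} We use the transfer principle of Cluckers and Loeser [CL]. For large $p$, whether an identity between integrals of constructible exponential functions holds, for all additive characters of given conductor, depends only on the residue field. In particular it does not depend on the characteristic of the local field. The orbital integrals attached to a fixed double coset are integrals of this kind. So the assumption gives (U) over $\FF_p$ for all large $p$, and Theorem 1 applies.

Let $f$ be the characteristic function of $K\nu(\varpi)K$, and let $q$ now denote the size of the residue field. The coefficients of $b(f^\vee)$ are universal Laurent polynomials in $q$, since the factor $\delta_B^{-1/2}$ cancels the half powers in $f^\vee$. The same holds for $G'$. By the triangularity of the Satake transform, $f'$ is a combination of the characteristic functions of a fixed finite set of double cosets, whose coefficients are universal Laurent polynomials in $q$. The identity $b(f^\vee)=b'(f'^\vee)$ holds for infinitely many $q$, hence identically. The matching of $f$ and $f'$ is now one identity of the above kind. By Theorem 1 and the transfer principle it holds over all $p$-adic fields with $p$ large. \done

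\begin{center}{\bf References}\end{center}
\small\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

[BD] J. Bernstein (r\'edig\'e par P. Deligne), Le ``centre'' de Bernstein, in {\em Repr\'esentations des groupes r\'eductifs sur un corps local}, Hermann, 1984.

[BH] C. Bushnell, G. Henniart, Generalized Whittaker models and the Bernstein center, {\em Amer. J. Math.} 125 (2003).

[Bo] A. Borel, Admissible representations of a semi-simple group over a local field with vectors fixed under an Iwahori subgroup, {\em Invent. Math.} 35 (1976).

[C] L. Clozel, The fundamental lemma for stable base change, {\em Duke Math. J.} 61 (1990).

[ChS] K. Y. Chan, G. Savin, Iwahori component of the Gelfand--Graev representation, {\em Math. Z.} 288 (2018).

[CL] R. Cluckers, F. Loeser, Constructible exponential functions, motivic Fourier transform and transfer principle, {\em Ann. of Math.} 171 (2010).

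[CS] W. Casselman, J. Shalika, The unramified principal series of $p$-adic groups II, {\em Compositio Math.} 41 (1980).

[F] Y. Flicker, Cusp forms on $GSp(4)$ with $SO(4)$-periods, {\em Int. J. Number Theory} 7 (2011).

[FGKV] E. Frenkel, D. Gaitsgory, D. Kazhdan, K. Vilonen, Geometric realization of Whittaker functions and the Langlands conjecture, {\em J. Amer. Math. Soc.} 11 (1998).

[FMS] M. Furusawa, K. Martin, J. Shalika, On central critical values of the degree four $L$-functions for $GSp(4)$: the fundamental lemma III, {\em Mem. Amer. Math. Soc.} 225 (2013).

[GHS] W. T. Gan, M. Harris, W. Sawin, Local parameters of supercuspidal representations, arXiv:2109.07737.

[GL] A. Genestier, V. Lafforgue, Chtoucas restreints pour les groupes r\'eductifs et param\'etrisation de Langlands locale, arXiv:1709.00978.

[H] T. Hales, On the fundamental lemma for standard endoscopy: reduction to unit elements, {\em Canad. J. Math.} 47 (1995).

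[Ha] G. Harder, Chevalley groups over function fields and automorphic forms, {\em Ann. of Math.} 100 (1974).

[J] H. Jacquet, Kloosterman identities over a quadratic extension II, {\em Ann. Sci. \'Ecole Norm. Sup.} 38 (2005).

[L] V. Lafforgue, Chtoucas pour les groupes r\'eductifs et param\'etrisation de Langlands globale, {\em J. Amer. Math. Soc.} 31 (2018).

[La] J.-P. Labesse, Fonctions \'el\'ementaires et lemme fondamental pour le changement de base stable, {\em Duke Math. J.} 61 (1990).

[Le] S. Leslie, A fundamental lemma for the Hecke algebra: the Jacquet--Rallis case, {\em J. Number Theory} 243 (2023).

[LMW] B. Lemaire, C. M{\oe}glin, J.-L. Waldspurger, Le lemme fondamental pour l'endoscopie tordue: r\'eduction aux \'el\'ements unit\'es, arXiv:1506.03383.

[Lu] G. Lusztig, Affine Hecke algebras and their graded version, {\em J. Amer. Math. Soc.} 2 (1989).

[M] Z. Mao, Relative Kloosterman integrals for $GL(3)$: III, {\em Canad. J. Math.} 45 (1993).

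[MW] Z. Mao, C. Wan, The unit and spherical Hecke fundamental lemmas for the Friedberg--Jacquet comparison, arXiv:2611.39863.

[MWa] C. M{\oe}glin, J.-L. Waldspurger, {\em Spectral decomposition and Eisenstein series}, Cambridge Univ. Press, 1995.

[N] B. C. Ng\^o, Le lemme fondamental de Jacquet et Ye en caract\'eristique positive, {\em Duke Math. J.} 96 (1999).

[SV] Y. Sakellaridis, A. Venkatesh, Periods and harmonic analysis on spherical varieties, {\em Ast\'erisque} 396 (2017).

[V] M.-F. Vign\'eras, The pro-$p$-Iwahori Hecke algebra of a reductive $p$-adic group I, {\em Compositio Math.} 152 (2016).

[Z] D. Zinoviev, Relation of orbital integrals on $SO(5)$ and $PGL(2)$, {\em Israel J. Math.} 106 (1998).

\end{document}
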